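\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\B}{\mathbf B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
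\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\scal}[1]{\langle #1\rangle}

\begin{document}

\title[The transport transition for the $n$-particle Anderson model]{The metal-insulator transport transition for the $n$-particle Anderson model, and its absence in one dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the metal-insulator transport transition of the multi-particle Anderson model on $\Z^d$ for every number of particles and at every energy. The single-site distribution may have any bounded, compactly supported density, and no localization is assumed for fewer particles. At each energy, either the transport exponent is at least $1/d$, or the eigenfunction correlators decay exponentially in the symmetrized distance. For $d=1$ we show that the second alternative always holds: any fixed number of particles is exponentially dynamically localized, for every disorder strength and every finite-range pair interaction.
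\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Finitely many interacting particles in a random potential are known to be localized at large disorder, at low energy, and for weak interactions when the one-particle system is completely localized \cite{CS1,AW,KN}. This paper describes the whole region of localization in terms of transport, and determines that region in dimension one.

For one particle, Germinet and Klein \cite{GK2} proved that three sets of energies coincide: those where the multiscale analysis (MSA) applies, those of strong dynamical localization, and those where the transport exponent vanishes. Elsewhere the exponent is at least $1/(2d)$. Klein, Nguyen and Rojas-Molina \cite{KNR} obtained such a characterization for two particles. It concerns an interval at the bottom of the spectrum, inside the region of one-particle localization, and the lower bound on the exponent is $1/(20d)$. We remove the restrictions on the number of particles and on the energy, and the hypothesis on smaller systems. We also raise the lower bound to $1/d$ for every $n$, which improves the constant of \cite{GK2} even for $n=1$.

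For three or more particles the choice of distance matters. Aizenman and Warzel \cite{AW} proved exponential decay of the eigenfunction correlators in the Hausdorff distance. This does not exclude tunneling from $(a,a,b)$ to $(a,b,b)$ for distant $a$ and $b$, and they left decay in the symmetrized distance open. Chulaevsky \cite{C1} gave a two-volume Wegner estimate in that distance under a regularity condition on the conditional law of the sample mean. It led to subexponential decay of the correlators for a class of regular densities \cite{CS2}; see also \cite{BM}. As remarked in \cite{KNR}, the same condition extends their characterization at the bottom of the spectrum to $n$ particles. We prove the two-volume estimate for every bounded density, and obtain exponential decay in the symmetrized distance throughout the region of localization.

In dimension one, a single particle is localized at any disorder \cite{KS}. Since the work of Shepelyansky \cite{Sh}, two interacting particles have been expected to remain localized, with a much longer localization length. To our knowledge, the existing proofs require large disorder, low energy or a weak interaction. We prove complete localization for any number of particles with none of these assumptions.

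The proofs use several earlier ideas. We follow the scheme of \cite{GK2,KNR}, and the induction on the number of particles of \cite{CS1,AW}. The doubling of scales is modeled on \cite{AW}, and the first step of our MSA on \cite{GK1}. The passage from a fixed energy to an interval follows \cite{ETV,C2}, and the geometry in the Wegner estimate is that of \cite{C1}. The exponent $1/d$ comes from a count of states, as in Guarneri's bound \cite{G}. We work with absorbing boundaries; these, and the bound \eqref{ward} below, are also basic tools in the preprint \cite{O} on the planar one-particle model.

The one-dimensional argument has a separate mechanism. A martingale estimate finds two sites on which the conditional mean of a bounded function of the Green's function hardly depends. By analyticity, the potential at these sites can be moved to a large imaginary value, where it acts as a wall. The use of walls goes back to Simon and Spencer \cite{SS}, who needed unbounded potentials.

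Section~\ref{S:main} states the results. Section~\ref{S:prelim} treats configurations that split into distant groups. Section~\ref{S:slow} derives the initial step of the MSA from slow transport, and Section~\ref{S:msa} carries out the MSA. Section~\ref{S:dyn} extracts dynamical localization and completes the characterization. Section~\ref{S:one} deals with $d=1$. The Wegner estimates are proved in Appendix~\ref{A:W}.

\section{Main definitions and results}\label{S:main}

\begin{definition}
The $n$-particle Anderson model is the operator
\[
H=H^{(n)}=-\Delta+\sum_{a\in\Z^d}\omega_aN_a+U\qquad\text{on }\ell^2(\Z^{nd}),
\]
where:
\begin{enumerate}[(i)]
\item $\Delta$ is the discrete Laplacian, and $N_a$ is multiplication by $N_a(\x)=\#\{i:x_i=a\}$, for $\x=(x_1,\dots,x_n)\in(\Z^d)^n$.
\item The $\omega_a$ are independent, with a common bounded density $\rho$ supported in $[0,M]$.
\item $U(\x)=\sum_{i<j}\widetilde U(x_i-x_j)$, where $\widetilde U\colon\Z^d\to\R$ is even and vanishes outside $[-r_0,r_0]^d$, $r_0\ge1$.
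\end{enumerate}
\end{definition}

We make no assumption on the sign or size of $\widetilde U$. By ergodicity, the spectrum of $H^{(n)}$ is almost surely a fixed compact set $\Sigma^{(n)}$. We use the following notation.

\begin{enumerate}[(i)]
\item $\abs{\cdot}$ is the maximum norm, $\scal t=\sqrt{1+t^2}$, and $\diam\x=\max_{i,j}\abs{x_i-x_j}$.
\item The symmetrized distance is $d_S(\x,\y)=\min_\pi\max_i\abs{x_{\pi(i)}-y_i}$, with $\pi$ ranging over permutations. The Hausdorff distance between the sets $\{x_i\}$ and $\{y_i\}$ is $d_H(\x,\y)$. Both are pseudo-distances, and
\[
\tfrac12\abs{\diam\x-\diam\y}\le d_H(\x,\y)\le d_S(\x,\y)\le\abs{\x-\y}.
\]
A $d_H$-ball of radius $r\ge1$ contains at most $Cr^{nd}$ configurations.
\item $\Lambda_L(a)=\{b\in\Z^d:\abs{b-a}\le L\}$, $\B_L(a)=\Lambda_L(a)^n$, and $\B_L=\B_L(0)$.
\item For $\Theta\subset\Z^{nd}$, $\partial\Theta$ is the set of nearest-neighbor pairs $(\bu,\bu')$ with $\bu\in\Theta$ and $\bu'\notin\Theta$. The sets of such $\bu$ and such $\bu'$ are $\partial_-\Theta$ and $\partial_+\Theta$.
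\item $H_\Theta$ is the restriction of $\chi_\Theta H\chi_\Theta$ to $\ell^2(\Theta)$, and $G_\Theta(z)=(H_\Theta-z)^{-1}$. The kernel $G_\Theta(\x,\y;z)$ is symmetric in $\x,\y$. For $\Omega\subset\Z^d$ we write $H_\Omega,G_\Omega$ when $\Theta=\Omega^n$, and we drop the subscript when $\Omega=\Z^d$.
\item The eigenfunction correlator is
\[
Q_\Omega(\x,\y;I)=\sup_{\abs f\le1}\abs{\scal{\delta_\x,(f\chi_I)(H_\Omega)\delta_\y}}\le1,
\]
where $f$ ranges over Borel functions.
\end{enumerate}

Transport is measured as in \cite{KNR}. For $\sharp\in\{S,H\}$, $p>0$ and $0\le g\in C_c^\infty(\R)$, let
\begin{align*}
M^{(n,\sharp)}(p,g,t,\y)&=\sum_{\bu}\scal{d_\sharp(\bu,\y)}^p\abs{\scal{\delta_\bu,e^{-itH}g(H)\delta_\y}}^2,\\
\cM^{(n,\sharp)}(p,g,T)&=\sup_\y\frac2T\int_0^\infty e^{-2t/T}\,\E M^{(n,\sharp)}(p,g,t,\y)\,dt,\\
\beta_{(n,\sharp)}(p,g)&=\liminf_{T\to\infty}\frac{\log\cM^{(n,\sharp)}(p,g,T)}{p\log T},
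\end{align*}
with $\beta_{(n,\sharp)}(p,g)=0$ if $g(H)=0$ almost surely. The local lower transport exponent is
\[
\beta_{(n,\sharp)}(E)=\sup_{p>0}\ \inf_{I\ni E}\ \sup_{0\le g\in C_c^\infty(I)}\beta_{(n,\sharp)}(p,g),
\]
where $I$ ranges over open intervals.

\begin{definition}
An energy $E$ belongs to
\begin{enumerate}[(i)]
\item $\Sigma^{(n,\sharp)}_{\rm TT}$ (trivial transport) if $\beta_{(n,\sharp)}(E)=0$;
\item $\Sigma^{(n,\sharp)}_{\rm SI}$ (strong insulator) if there is an open interval $I\ni E$ such that $\sup_\y\E\sup_tM^{(n,\sharp)}(p,g,t,\y)<\infty$ for all $p>0$ and $0\le g\in C_c^\infty(I)$;
\item $\Sigma^{(n)}_{\rm EXP}$ (exponential localization) if there are an open interval $I\ni E$ and $C,m>0$ such that $\E Q(\x,\y;I)\le Ce^{-m\,d_S(\x,\y)}$ for all $\x,\y$.
\end{enumerate}
\end{definition}

\begin{definition}\label{defMSA}
The cube $\B_L(a)$, $L\in\N$, is $(\theta,z)$-suitable if $z\notin\sigma(H_{\B_L(a)})$ and
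\[
\abs{G_{\B_L(a)}(\bu,\bv;z)}\le L^{-\theta}\quad\text{for all }\bu\in\B_{L/3}(a),\ \bv\in\partial_-\B_L(a).
\]
Let $p_L(\theta,z)$ be the probability that it is not; this does not depend on $a$. Recursively in $n$, we say that $E\in\Sigma^{(n)}_{\rm MSA}$ if
\begin{enumerate}[(a)]
\item $\liminf_{L\to\infty}p_L(\theta,E)=0$ for some $\theta>120nd$, and
\item $E-\Sigma^{(n-k)}\subset\Sigma^{(k)}_{\rm MSA}$ for $1\le k<n$.
\end{enumerate}
\end{definition}

Condition (b) lists the energies available to $k$ particles when the others are far away. It replaces the one-particle condition in the MSA of \cite{KNR}. The number $120$ is not optimized.

\begin{theorem}\label{T:main}
For all $n,d\ge1$ and $\sharp\in\{S,H\}$,
\[
\Sigma^{(n)}_{\rm MSA}=\Sigma^{(n)}_{\rm EXP}=\Sigma^{(n,\sharp)}_{\rm SI}=\Sigma^{(n,\sharp)}_{\rm TT}=\bigl\{E\in\R:\ \beta_{(n,\sharp)}(E)<\tfrac1d\bigr\}.
\]
\end{theorem}

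In particular, strong dynamical localization in the Hausdorff distance implies exponential decay in the symmetrized distance. For our model this upgrades the conclusions of \cite{AW,KN} in all the regimes treated there.

In one dimension there is no transition.

\begin{theorem}\label{T:one}
Let $d=1$. For every $n$, $\rho$ and $\widetilde U$ there are $C,m>0$ such that
\[
\E\sup_{\abs f\le1}\abs{\scal{\delta_\x,f(H^{(n)}_\Omega)\delta_\y}}\le Ce^{-m\,d_S(\x,\y)}
\]
for every finite or infinite interval $\Omega\subset\Z$ and all $\x,\y\in\Omega^n$. In particular $\Sigma^{(n)}_{\rm EXP}=\R$ and, by the RAGE theorem, $H^{(n)}$ almost surely has pure point spectrum.
\end{theorem}

The symmetrized distance enters both theorems through the following estimate, whose absence confined \cite{KNR} to two particles.

\begin{theorem}\label{T:W}
Let $\ell\in\N$ and $d_S(\x,\y)>6n\ell$. If $\Theta_1\subset\{\bu:d_S(\bu,\x)\le\ell\}$ and $\Theta_2\subset\{\bu:d_S(\bu,\y)\le\ell\}$, then for all $\eps>0$
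\[
\P\bigl\{\dist\bigl(\sigma(H_{\Theta_1}),\sigma(H_{\Theta_2})\bigr)\le\eps\bigr\}\le4n\norm\rho_\infty\abs{\Theta_1}\abs{\Theta_2}\,\eps.
\]
\end{theorem}

\begin{remark}
We do not prove that the constant $1/d$ is optimal for $d\ge2$. The constants $C$ and $m$ depend on $n$, so nothing is claimed at positive particle density.
\end{remark}

\section{Preliminaries}\label{S:prelim}

The letters $C,c$ denote positive constants that may change from line to line. They may depend on the model, the energy $E$ and fixed parameters, but not on scales, configurations, domains or $z$. We write $D_\delta(E)=\{z:\abs{z-E}<\delta,\ \Im z>0\}$.

\subsection{A priori bounds}

We use the weak $L^1$ estimate of \cite{AENSS}, in the form given in \cite[Section 2]{AW}.

\begin{lemma}\label{L:weak}
Let $A$ be a fixed bounded operator on $\ell^2(\Theta)$ with $\Im A\le-\eta$ for some $\eta>0$. Let $\varphi$ be supported in $\{N_a\ge1\}$ and $\psi$ in $\{N_b\ge1\}$. Then
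\[
\P\Bigl\{\Bigl|\Bigl\langle\varphi,\Bigl(A+\sum_{e\in\{a,b\}}\omega_eN_e\Bigr)^{-1}\psi\Bigr\rangle\Bigr|>t\Bigr\}\le\frac{C\norm\varphi\norm\psi}{t},
\]
where $C$ depends only on $\rho$.
\end{lemma}

Consequently,
\begin{equation}\label{apriori}
\E\abs{G_\Theta(\x,\y;z)}^s\le C_s\qquad(0<s<1)
\end{equation}
for all $\Theta$ and $\Im z>0$. For finite $\Theta$ we also have the Wegner estimate (see Appendix~\ref{A:W})
\begin{equation}\label{wegner}
\P\{\norm{G_\Theta(z)}\ge t\}\le C\abs\Theta/t\qquad(z\in\mathbb C).
\end{equation}
For finite $\Theta$, moment bounds such as \eqref{apriori} extend to real $z$ by Fatou's lemma.

We use two consequences of \eqref{apriori} without comment. First, if one fractional moment of a Green's function is exponentially small, then so is every other, by H\"older's inequality. Second, exponential smallness of fractional moments survives multiplication by a Green's function and summation of polynomially many terms, by the Cauchy--Schwarz inequality.

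For $\Theta_1\subset\Theta_2$, $\x\in\Theta_1$ and $\y\in\Theta_2$, the geometric resolvent identity reads
\begin{equation}\label{gri}
G_{\Theta_2}(\x,\y)=G_{\Theta_1}(\x,\y)+\sum_{(\bu,\bu')\in\partial\Theta_1,\ \bu'\in\Theta_2}G_{\Theta_1}(\x,\bu)\,G_{\Theta_2}(\bu',\y),
\end{equation}
where the first term on the right is $0$ if $\y\notin\Theta_1$. We also recall the Combes--Thomas estimate (e.g., \cite[Appendix B]{KNR}): if $\dist(z,\sigma(H_\Theta))\ge\delta$, then $\abs{G_\Theta(\x,\y;z)}\le C_\delta e^{-c_\delta\abs{\x-\y}}$.

\subsection{Configurations that split into distant groups}

To treat both main theorems at once, we fix a family $\cD$ of domains $\Omega\subset\Z^d$. We also fix compact sets $S_k$ such that $\sigma(H^{(k)}_\Omega)\subset S_k$ almost surely for every $\Omega\in\cD$.
\begin{itemize}
\item For Theorem~\ref{T:main}, $\cD=\{\Z^d\}$ and $S_k=\Sigma^{(k)}$.
\item For Theorem~\ref{T:one}, $\cD$ consists of all intervals of $\Z$, and $S_k$ is a large interval.
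\end{itemize}

\begin{definition}
We say that $E\in\Sigma^{(n)}_{\rm FM}$ if there are $\delta,C,m>0$ such that
\[
\E\abs{G_\Omega(\x,\y;z)}^{1/2}\le Ce^{-m\,d_H(\x,\y)}\quad\text{for all }\Omega\in\cD,\ \x,\y\in\Omega^n,\ z\in D_\delta(E).
\]
We say that the subsystems are localized at $E$ if $E-S_{n-k}\subset\Sigma^{(k)}_{\rm FM}$ for $1\le k<n$. For $n=1$ this condition is empty.
\end{definition}

Given $\x\in\Omega^n$ and $\ell\in\N$, let $W_j$ be the connected component of $\bigcup_i\Lambda_\ell(x_i)$ that contains $x_j$, and set
\[
\Theta_\ell(\x)=\Omega^n\cap(W_1\times\dots\times W_n).
\]
Every $\bu\in\Theta_\ell(\x)$ satisfies $\abs{\bu-\x}\le3n\ell$. If $(\bu,\bu')\in\partial\Theta_\ell(\x)$ and $\bu'\in\Omega^n$, we call $\bu$ an \emph{exit point}. In that case $\bu'$ has a particle outside $\bigcup_i\Lambda_\ell(x_i)$, so $d_H(\bu',\x)>\ell$ and $d_H(\bu,\x)\ge\ell$.

\begin{lemma}\label{L:box}
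If $E\in\Sigma^{(n)}_{\rm FM}$, there is $\delta>0$ such that
\[
\E\abs{G_{\Theta_\ell(\x)}(\x,\bu;z)}^{1/2}\le Ce^{-c\ell}
\]
for all exit points $\bu$ and all $z$ with $\abs{z-E}<\delta$ and $\Im z\ge0$.
\end{lemma}

\begin{proof}
Let $\Theta=\Theta_\ell(\x)$ and $\Im z>0$. By \eqref{gri},
\[
G_\Theta(\bu,\x)=G_\Omega(\bu,\x)-\sum_{(\bv,\bv')}G_\Theta(\bu,\bv)\,G_\Omega(\bv',\x).
\]
Each $G_\Omega$ on the right connects points at $d_H$-distance at least $\ell$, and there are $O(\ell^{nd})$ terms. Real $z$ are obtained by Fatou's lemma.
\end{proof}

\begin{proposition}\label{P:split}
Suppose the subsystems are localized at $E$. There is $\delta>0$ with the following property. Let $\Omega\in\cD$, $\x,\y\in\Theta\subset\Omega^n$, and $D\ge0$ satisfy
\[
\diam\x\ge D,\qquad d_H(\x,\y)\ge D,\qquad\{\bu\in\Omega^n:\abs{\bu-\x}<D\}\subset\Theta.
\]
Then $\E\abs{G_\Theta(\x,\y;z)}^s\le Ce^{-cD}$ for $0<s<1$ and $z\in D_\delta(E)$, and also for $z=E$ if $\Theta$ is finite. In particular, for all $\x,\y\in\Omega^n$ and $z\in D_\delta(E)$,
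\begin{equation}\label{split}
\E\abs{G_\Omega(\x,\y;z)}^s\le C\exp\bigl(-c\min\{d_H(\x,\y),\,\max(\diam\x,\diam\y)\}\bigr).
\end{equation}
\end{proposition}

\begin{proof}
By compactness, we can choose $\delta$ so that, for each $k<n$, Lemma~\ref{L:box} holds for $k$ particles with uniform constants at all $z'$ in the upper half-plane with $\dist(z',E-S_{n-k})<2\delta$.

By \eqref{apriori} we may assume that $D$ is large, and hence that $n\ge2$. Let $\ell=\lfloor D/(4n)\rfloor$. Then $\Theta_\ell(\x)\subset\Theta$ and $\y\notin\Theta_\ell(\x)$. By \eqref{gri}, it suffices to show that $\E\abs{G_{\Theta_\ell(\x)}(\x,\bu;z)}^{1/2}\le Ce^{-c\ell}$ for every exit point $\bu$.

Order the particles along a coordinate in which $\diam\x$ is attained, and cut at the largest gap. This splits $\x$ into two groups $\x_A,\x_B$ at distance at least $D/n$. Their $\ell$-neighborhoods are at distance at least $D/(2n)>r_0$. Hence $\Theta_\ell(\x)=\Theta_A\times\Theta_B$, where $\Theta_A=\Theta_\ell(\x_A)$ and $\Theta_B=\Theta_\ell(\x_B)$. Moreover,
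\[
H_{\Theta_\ell(\x)}=H_{\Theta_A}\otimes1+1\otimes H_{\Theta_B},
\]
and the two summands are independent.

We may assume that $\bu_A$ is an exit point of $\Theta_A$. Let $k$ be the number of particles in $\x_A$. Expanding in real normalized eigenfunctions $\psi_j$ of $H_{\Theta_B}$, with eigenvalues $\lambda_j$, gives
\[
G_{\Theta_\ell(\x)}(\x,\bu;z)=\sum_j\psi_j(\x_B)\psi_j(\bu_B)\,G_{\Theta_A}(\x_A,\bu_A;z-\lambda_j).
\]
There are $O(\ell^{nd})$ terms. Condition on $H_{\Theta_B}$. If $\dist(\lambda_j,S_{n-k})<\delta$, the last factor has exponentially small moments, by the choice of $\delta$.

Otherwise, extend $\psi_j$ by zero. Then $(H^{(n-k)}_\Omega-\lambda_j)\psi_j$ has bounded norm and is supported at distance greater than $\ell$ from $\x_B$. The Combes--Thomas estimate for $H^{(n-k)}_\Omega$ gives $\abs{\psi_j(\x_B)}\le Ce^{-c\ell}$, and we apply \eqref{apriori} to the last factor.
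\end{proof}

\section{Slow transport implies the initial step}\label{S:slow}

In this section $\cD=\{\Z^d\}$, and we omit the index $\sharp=H$. If $h$ is smooth, then for every $q$
\begin{equation}\label{smooth}
\abs{\scal{\delta_\bu,h(H)\delta_\bv}}\le C_{h,q}\scal{\abs{\bu-\bv}}^{-q},
\end{equation}
where $C_{h,q}$ depends on bounds for finitely many derivatives of $h$ on a fixed compact interval. Indeed, $h$ can be approximated on that interval within $O(m^{-q})$ by a polynomial of degree $m$, and such a polynomial in $H$ has range at most $m$.

We first show that subsystems cannot move faster than the whole system.

\begin{proposition}\label{P:inherit}
If $1\le k<n$ and $\lambda_0\in\Sigma^{(n-k)}$, then $\beta_{(k)}(E-\lambda_0)\le\beta_{(n)}(E)$.
\end{proposition}

\begin{proof}
Fix $p$ and an open interval $I\ni E$. Choose $\delta>0$ and $0\le g\in C_c^\infty(I)$ with $g=1$ on $[E-2\delta,E+2\delta]$. Let $0\le h\in C_c^\infty(\R)$ be supported within distance $\delta$ of $E-\lambda_0$. It suffices to show that
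\begin{equation}\label{inherit}
\cM^{(k)}(p,h,T)\le C\,\cM^{(n)}(p,g,T)\qquad\text{for all }T.
\end{equation}

Since $\lambda_0\in\Sigma^{(n-k)}$, there is $\bw\in\Z^{(n-k)d}$ such that the averaged spectral measure $\nu$ of $\delta_\bw$ for $H^{(n-k)}$ charges $(\lambda_0-\delta,\lambda_0+\delta)$. Fix $\x\in\Z^{kd}$. Let $\bw_j$ be $\bw$ with every particle translated by $(j,0,\dots,0)$, and put $\y_j=(\x,\bw_j)$. Let $K=H^{(k)}\otimes1+1\otimes H^{(n-k)}$, where the two summands have independent potentials.

For fixed $\bu,\bv$ and continuous $F$,
\[
\lim_{j\to\infty}\E\abs{\scal{\delta_{(\bu,\bv_j)},F(H^{(n)})\delta_{\y_j}}}^2=\E\abs{\scal{\delta_\bu\otimes\delta_\bv,F(K)\,\delta_\x\otimes\delta_\bw}}^2.
\]
For a polynomial $F$ the two expectations agree once $j$ is large, and the general case follows by uniform approximation. Also, $d_H((\bu,\bv_j),\y_j)\ge d_H(\bu,\x)$ for large $j$. Take $F(s)=e^{-its}g(s)$. Fatou's lemma, and the spectral theorem for the second factor, give
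\[
\liminf_{j\to\infty}\E M^{(n)}(p,g,t,\y_j)\ge\int\E M^{(k)}(p,g(\cdot+\lambda),t,\x)\,d\nu(\lambda).
\]

If $\abs{\lambda-\lambda_0}<\delta$, then $h=h\,g(\cdot+\lambda)$. By \eqref{smooth} and Schur's test, $h(H^{(k)})$ is bounded on $\ell^2$ with weight $\scal{d_H(\cdot,\x)}^p$, uniformly in $\x$ and in the potential. Hence $M^{(k)}(p,h,t,\x)\le CM^{(k)}(p,g(\cdot+\lambda),t,\x)$ for these $\lambda$. Averaging in $t$, using Fatou's lemma again, and taking the supremum over $\x$ proves \eqref{inherit}.
\end{proof}

The next proposition explains why the threshold does not depend on $n$. When the subsystems are localized, only configurations of small diameter matter, and a cube of side $L$ contains about $L^d$ of them.

\begin{proposition}\label{P:slow}
Suppose the subsystems are localized at $E$ and $\beta_{(n)}(E)<1/d$. Then $\liminf_{L\to\infty}p_L(\theta,E)=0$ for every $\theta>0$.
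\end{proposition}

\begin{proof}
Choose $\beta_{(n)}(E)<\beta_0<\beta_1<1/d$, and then $\alpha\in(0,\beta_1)$ and $J\in\N$ with
\[
\beta_1d+\alpha\bigl((n-1)d+2\bigr)\le1,\qquad J\alpha\ge\theta+nd+2.
\]
Let $p$ be large, to be fixed below. There are $0\le g\in C_c^\infty(\R)$, equal to $1$ near $E$, and arbitrarily large $T$ such that $\cM^{(n)}(p,g,T)\le T^{p\beta_0}$. We work with these $T$, and set
\[
z_0=E+2i/T,\qquad r=T^{\beta_1},\qquad w=T^\alpha,\qquad L=\lceil3(J+1)r\rceil.
\]
Note that $L\le T$ for large $T$.

\emph{Decay at $z_0$.} We have $G(z_0)g(H)=i\int_0^\infty e^{-it(H-E)}e^{-2t/T}g(H)\,dt$. By the Cauchy--Schwarz inequality,
\[
\E\sum_\bv\scal{d_H(\bv,\bu)}^p\abs{\scal{\delta_\bv,G(z_0)g(H)\delta_\bu}}^2\le T^2\cM^{(n)}(p,g,T).
\]
The function $(1-g(s))/(s-z_0)$ satisfies \eqref{smooth} uniformly in $T$. Therefore
\begin{equation}\label{z0}
\E\abs{G(\bv,\bu;z_0)}^2\le CT^{2+p\beta_0}\scal{d_H(\bv,\bu)}^{-p}.
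\end{equation}
Let $V(\bu)=\{\bv:d_H(\bv,\bu)\le r,\ \diam\bv\le\diam\bu+w\}$. If $\bv\notin V(\bu)$, then either $d_H(\bv,\bu)>r$, or both $\diam\bv>w$ and $d_H(\bv,\bu)>w/2$. By \eqref{z0} and \eqref{split},
\begin{equation}\label{far}
\E\abs{G(\bv,\bu;z_0)}^{1/2}\le CT^{(2-p(\beta_1-\beta_0))/4}\qquad(\bv\notin V(\bu)).
\end{equation}

\emph{The good event.} Let $\Theta=\{\bu\in\B_L:\diam\bu\le(J+1)w\}$. Define linear maps $R,Y\colon\ell^2(\Theta)\to\ell^2(\Z^{nd})$ by
\[
R\delta_\bu=\chi_{V(\bu)}G(z_0)\delta_\bu,\qquad Y=(H-z_0)R-1.
\]
The vector $Y\delta_\bu$ is supported within $d_H$-distance $r+1$ of $\bu$, and equals $-(H-z_0)(1-\chi_{V(\bu)})G(z_0)\delta_\bu$. So it involves only the values $G(\bv,\bu;z_0)$ with $\bv\notin V(\bu)$ and $d_H(\bv,\bu)\le r+2$. There are $O(T^{2nd})$ such pairs $(\bu,\bv)$. By \eqref{far}, we can fix $p$ so large that $\P\{\norm Y>T^{-J\alpha}\}\to0$.

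Next, $\abs\Theta\le Cr^dw^{(n-1)d}\le CT^{1-2\alpha}$. Using \eqref{wegner}, we see that with probability tending to $1$,
\begin{equation}\label{good}
\norm Y\le T^{-J\alpha},\qquad\norm{G_\Theta(z_0)}\le T^{1-\alpha},\qquad\norm{G_{\B_L}(E)}\le L^{nd+1}.
\end{equation}

\emph{Passing to the real axis.} Assume \eqref{good}, and let $\x\in\B_{L/3}$ with $\diam\x\le w$. Set $\varphi_0=\delta_\x$ and, for $1\le j\le J$,
\[
f_j=R\varphi_{j-1},\qquad\varphi_j=(E-z_0)f_j.
\]
By induction, $f_j$ is supported where $d_H(\cdot,\x)\le jr$ and $\diam\le(j+1)w$. This set lies in $\Theta\cap\B_{L-2}$. Thus $(H_\Theta-z_0)f_j=\chi_\Theta(1+Y)\varphi_{j-1}$, and \eqref{good} gives $\norm{\varphi_j}\le4T^{-\alpha}\norm{\varphi_{j-1}}$.

Since $(H-E)f_j=\varphi_{j-1}-\varphi_j+Y\varphi_{j-1}$, the sum $f=\sum_jf_j$ satisfies
\[
(H_{\B_L}-E)f=\delta_\x+\xi,\qquad\norm\xi\le CT^{-J\alpha}.
\]
As $f$ vanishes on $\partial_-\B_L$, for $\bv\in\partial_-\B_L$ and large $T$ we obtain
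\[
\abs{G_{\B_L}(\bv,\x;E)}\le L^{nd+1}\norm\xi\le L^{-\theta}.
\]
For the remaining $\x\in\B_{L/3}$, those with $\diam\x>w$, apply Proposition~\ref{P:split} to $\B_L$ with $D=w$. By Markov's inequality, the same bound holds for all of them with probability tending to $1$.
\end{proof}

\section{The multiscale analysis}\label{S:msa}

\subsection{A finite-volume criterion}

Let $\Omega\in\cD$, $a\in\Omega$, $L\in\N$ and $\Im z>0$. All configurations below lie in $\Omega^n$. Let $H^{a,L}$ be the restriction of $H$ to $\B_{L+1}(a)\cap\Omega^n$, with $\omega_b$ replaced by $-i$ whenever $\abs{b-a}=L+1$. Let $G^{a,L}=(H^{a,L}-z)^{-1}$, and let $\Pi$ be the projection onto $\B_{L+1}(a)\setminus\B_L(a)$. For $\x\in\B_L(a)$, define
\[
\tau_L(a,\x)=\norm{\Pi G^{a,L}\delta_\x}.
\]
This quantity depends only on the potential in $\Lambda_L(a)$. Since $-\Im(H^{a,L}-z)\ge\Pi$, we have $\norm{\Pi G^{a,L}\varphi}^2\le\Im\scal{\varphi,G^{a,L}\varphi}$ for all $\varphi$. In particular,
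\begin{equation}\label{ward}
\tau_L(a,\x)^2\le\Im G^{a,L}(\x,\x),\qquad\norm{\Pi G^{a,L}\Pi}\le1.
\end{equation}
The second bound lets us compare finite and infinite volume with no loss in the fractional exponent.

\begin{lemma}\label{L:abs}
Let $\x\in\B_L(a)$. Then
\begin{equation}\label{compare}
\tau_L(a,\x)\le C\sum_{\y\in\B_{L+2}(a)\setminus\B_L(a)}\abs{G_\Omega(\y,\x;z)}.
\end{equation}
If $\abs{a-b}>2L+4$ and $\y\in\B_L(b)$, then
\begin{equation}\label{decouple}
\E\abs{G_\Omega(\x,\y;z)}^{1/4}\le CL^{2(d-1)}\,\E\tau_L(a,\x)^{1/4}\;\E\tau_L(b,\y)^{1/4}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\psi$ be the restriction of $G_\Omega\delta_\x$ to $\B_{L+1}(a)$. Then $(H^{a,L}-z)\psi=\delta_\x+\zeta$, where $\zeta=\Pi\zeta$ and $\norm\zeta$ is bounded by the right side of \eqref{compare}. Thus $\Pi G^{a,L}\delta_\x=\Pi\psi-\Pi G^{a,L}\Pi\zeta$, and \eqref{compare} follows from \eqref{ward}.

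For \eqref{decouple}, extend $\varphi=G^{a,L}\delta_\x$ by zero. Then
\[
(H_\Omega-z)\varphi=\delta_\x+\xi,\qquad\xi=\sum_{e:\ L<\abs{e-a}\le L+2}\kappa_e\xi_e.
\]
For $\abs{e-a}=L+1$ we take $\kappa_e=\omega_e+i$ and $\xi_e=N_e\varphi$. For $\abs{e-a}=L+2$ we take $\kappa_e=1$, and $\xi_e$ is the restriction of $-\Delta\varphi$ to $\{N_e\ge1\}$. In both cases $\xi_e$ is supported in $\B_{L+2}(a)\cap\{N_e\ge1\}$, depends only on the potential in $\Lambda_L(a)$, and satisfies $\norm{\xi_e}\le C\tau_L(a,\x)$.

Define $\varphi',\xi',\xi'_{e'}$ in the same way from $b$ and $\y$. We have $G_\Omega\delta_\x=\varphi-G_\Omega\xi$ and $G_\Omega\delta_\y=\varphi'-G_\Omega\xi'$. The cubes $\B_{L+2}(a)$ and $\B_{L+2}(b)$ are disjoint, and $G_\Omega$ is symmetric. Hence, with $\top$ denoting the transpose,
\[
G_\Omega(\y,\x)=-(G_\Omega\delta_\y)^\top\xi=(\xi')^\top G_\Omega\,\xi.
\]
Expand this into $O(L^{2(d-1)})$ terms indexed by $(e,e')$. The sites $e,e'$ lie outside $\Lambda_L(a)\cup\Lambda_L(b)$. After bounding the coefficients $\kappa$ by constants, we average each term over $\omega_e,\omega_{e'}$ using Lemma~\ref{L:weak}. Its moment of order $1/4$ is at most $C(\tau_L(a,\x)\tau_L(b,\y))^{1/4}$, and these two factors are independent.
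\end{proof}

Let $X_L(a)=\{\x\in\Omega^n:N_a(\x)\ge1,\ \diam\x\le L/3\}\subset\B_{L/3}(a)$, and
\[
\cT_L(z)=\sup_{\Omega\in\cD,\ a\in\Omega}\ \sum_{\x\in X_L(a)}\E\tau_L(a,\x)^{1/4}.
\]

\begin{proposition}\label{P:crit}
Suppose the subsystems are localized at $E$. There are $\eps_0>0$ and $L_*$ with the following property. If, for some $L_0\ge L_*$ and $\delta'>0$,
\[
L_0^{3(d-1)}\cT_{L_0}(z)\le\eps_0\qquad\text{for all }z\in D_{\delta'}(E),
\]
then $E\in\Sigma^{(n)}_{\rm FM}$.
\end{proposition}

\begin{proof}
Decrease $\delta'$ so that \eqref{split} holds on $D_{\delta'}(E)$, and put $q=3(d-1)$. Let $L\ge4$ and $L'=2L+4\le3L$. We estimate $\cT_{L'}$ by \eqref{compare}.

Consider $\x\in X_{L'}(a)$ and $\y\in\B_{L'+2}(a)\setminus\B_{L'}(a)$. Then $\y$ has a particle at one of the $O(L^{d-1})$ sites $b$ with $L'<\abs{b-a}\le L'+2$, and $d_H(\x,\y)\ge L$. If both diameters are at most $L/3$, then $\x\in X_L(a)$ and $\y\in X_L(b)$, and we use \eqref{decouple}. For the other pairs, which are polynomially many, we use \eqref{split}. This gives
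\begin{equation}\label{double}
\cT_{2L+4}\le C_1L^q\,\cT_L^2+C_1e^{-cL}.
\end{equation}

Let $L_{k+1}=2L_k+4$, so that $L_k+4=2^k(L_0+4)$. Put $u_k=2\cdot3^qC_1L_k^q\cT_{L_k}$. If $L_*$ is large, \eqref{double} gives
\[
u_{k+1}\le\tfrac12u_k^2+\tfrac12e^{-2^{k+1}}.
\]
Choose $\eps_0$ so that the hypothesis implies $u_0\le e^{-1}$. Then $u_k\le e^{-2^k}$ for all $k$.

Finally, let $D=d_H(\x,\y)$ be large. If $\x$ or $\y$ has diameter greater than $D/40$, then \eqref{split} gives the required decay. Otherwise $\abs{x_1-y_1}>D/2$. Take the largest $k$ with $L_{k+1}\le D/2$. Then $4L_k+12>D/2$, so $L_k/3\ge D/40$. Thus $\x\in X_{L_k}(x_1)$ and $\y\in X_{L_k}(y_1)$, and \eqref{decouple} yields $\E\abs{G_\Omega(\x,\y;z)}^{1/4}\le Ce^{-cD}$.
\end{proof}

\subsection{From the initial step to the criterion}

\begin{proposition}\label{P:msa}
Let $\cD=\{\Z^d\}$. Suppose the subsystems are localized at $E$, and $\liminf_Lp_L(\theta,E)=0$ for some $\theta>120nd$. Then $E\in\Sigma^{(n)}_{\rm FM}$.
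\end{proposition}

\begin{proof}
Decrease $\theta$ slightly, keeping $\theta>120nd$, and write $p_L=p_L(\theta,z)$. For fixed $L$, $G_{\B_L}(z)\to G_{\B_L}(E)$ almost surely as $z\to E$. Hence, for every $\eps>0$, there are arbitrarily large $L_0$, and $\delta'>0$ depending on $L_0$, such that $p_{L_0}\le\eps$ on $D_{\delta'}(E)$. We take $\delta'$ so small that Proposition~\ref{P:split} applies.

Let $\kappa=36nd$. We claim that, for large $L$,
\begin{equation}\label{first}
p_{24L}\le C_2\,p_L^2+C_2L^{-\kappa-1}.
\end{equation}
Write $G'=G_{\B_{24L}}(z)$ and $R_j=4(j+1)L$ for $j=1,2,3$. Choose a set $\Gamma_j$ of at most $C$ points on the sphere $\abs b=R_j+1$ such that every site of that sphere is within $L/6$ of $\Gamma_j$. Call $j$ \emph{good} if $\B_L(b)$ is $(\theta,z)$-suitable for all $b\in\Gamma_j$. These three events are independent. So at least two indices are good, except with probability $Cp_L^2$.

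By \eqref{wegner} and Proposition~\ref{P:split}, the following also hold, except with probability $CL^{-\kappa-1}$:
\begin{itemize}
\item $G'$ and the three operators $G_{\B_{R_j}}(z)$ have norm at most $L^{\kappa+nd+1}$;
\item $\abs{G'(\bu,\bv)}\le e^{-cL}$ whenever $\bv\in\partial_-\B_{24L}$, $\bu\in\partial_+\B_{R_j}$ and $\diam\bu>L/6$.
\end{itemize}
Fix $\bv\in\partial_-\B_{24L}$, and let $m(R)=\max_{\bu\in\B_R}\abs{G'(\bu,\bv)}$. Every $\bu\in\partial_+\B_{R_j}$ with $\diam\bu\le L/6$ lies in $\B_{L/3}(b)$ for some $b\in\Gamma_j$. If $j$ is good, we apply \eqref{gri} first to $\B_{R_j}$ and then to these cubes $\B_L(b)$. This gives
\[
m(R_j)\le L^{\kappa+3nd+2-\theta}\,m(R_j+2L)+e^{-cL/2}.
\]
The function $m$ is nondecreasing. Using two good indices, and then the bound on $\norm{G'}$, we find
\[
m(8L)\le L^{3\kappa+7nd+5-2\theta}+2e^{-cL/2}\le(24L)^{-\theta},
\]
because $3\kappa+7nd+5\le120nd<\theta$. This proves \eqref{first}.

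Take $\eps\le24^{-\kappa}/(2C_2)$, take $L_0$ large, and let $L_k=24^kL_0$. By \eqref{first} and induction, $p_{L_k}\le\eps$ for all $k$, and
\[
L_{k+1}^\kappa p_{L_{k+1}}\le\tfrac12L_k^\kappa p_{L_k}+C/L_k.
\]
Hence $p_L\le L^{-\kappa}$ on $D_{\delta'}(E)$ for $L=L_k$ with $k$ large.

For such $L$, let $\x\in X_L(a)$ and $\bu\in\partial_-\B_L(a)$. H\"older's inequality and \eqref{apriori} with $s=3/4$ give
\[
\E\abs{G_{\B_L(a)}(\x,\bu;z)}^{1/2}\le L^{-\theta/2}+Cp_L^{1/3}\le CL^{-12nd}.
\]
By \eqref{gri} and the Cauchy--Schwarz inequality, $\E\abs{G(\x,\y;z)}^{1/4}\le CL^{-5nd}$ for $\y\notin\B_L(a)$. Now \eqref{compare} gives $\cT_L(z)\le CL^{-3nd}$, and Proposition~\ref{P:crit} applies when $k$ is large.
\end{proof}

\section{Extracting dynamical localization}\label{S:dyn}

So far all decay has been in the Hausdorff distance, at a fixed energy. Theorem~\ref{T:W} converts it into decay in the symmetrized distance, on an interval.

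\begin{proposition}\label{P:efc}
If $E\in\Sigma^{(n)}_{\rm FM}$, there is an open interval $I\ni E$ such that
\[
\E Q_\Omega(\x,\y;I)\le Ce^{-c\,d_S(\x,\y)}\qquad\text{for all }\Omega\in\cD,\ \x,\y\in\Omega^n.
\]
\end{proposition}

\begin{proof}
Take $\delta$ from Lemma~\ref{L:box}, and let $I=(E-\frac\delta2,E+\frac\delta2)$ and $I'=(E-\delta,E+\delta)$. We may assume that $\ell=\lfloor d_S(\x,\y)/(20n^2)\rfloor$ is large. Put $\Theta_\x=\Theta_\ell(\x)$ and
\[
\phi_\x(\lambda)=\sum_{(\bu,\bu')\in\partial\Theta_\x,\ \bu'\in\Omega^n}\abs{G_{\Theta_\x}(\x,\bu;\lambda)},
\]
and define $\Theta_\y,\phi_\y$ likewise. By Lemma~\ref{L:box}, $\E\int_{I'}\phi_\x^{1/2}\,d\lambda\le C\eps^5$, where $\eps=e^{-c_1\ell}$ for some $c_1>0$.

Suppose some $\lambda\in I$ satisfies $\dist(\lambda,\sigma(H_{\Theta_\x}))\ge\eps$ and $\phi_\x(\lambda)>\eps$. Within distance $\eps/2$ of $\lambda$, the function $\phi_\x$ is Lipschitz with constant $C\ell^{nd}\eps^{-2}$. So $\phi_\x>\eps/2$ on a subinterval of $I'$ of length $c\ell^{-nd}\eps^3$. By Markov's inequality, the probability that such a $\lambda$ exists is at most $C\ell^{nd}\eps^{3/2}$. The same holds for $\y$.

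By Theorem~\ref{T:W}, with $3n\ell$ in place of $\ell$, the spectra of $H_{\Theta_\x}$ and $H_{\Theta_\y}$ are more than $2\eps$ apart, except with probability $C\ell^{2nd}\eps$. Thus, except with probability $C\ell^{2nd}\eps$, we have $I=I_\x\cup I_\y$, where
\[
I_\x=\{\lambda\in I\setminus\sigma(H_{\Theta_\x}):\phi_\x(\lambda)\le\eps\}
\]
and $I_\y$ is defined in the same way.

Let $\mu_{\bu,\y}=\scal{\delta_\bu,\chi_{(\cdot)}(H_\Omega)\delta_\y}$. These measures have total variation at most $1$, and $Q_\Omega(\x,\y;I)=\abs{\mu_{\x,\y}}(I)$. Their densities $\psi_\lambda(\bu)=d\mu_{\bu,\y}/d\mu_{\y,\y}$ solve the difference equation $H_\Omega\psi_\lambda=\lambda\psi_\lambda$ for $\mu_{\y,\y}$-almost every $\lambda$. For such $\lambda\in I_\x$,
\[
\psi_\lambda(\x)=\sum_{(\bu,\bu')}G_{\Theta_\x}(\x,\bu;\lambda)\,\psi_\lambda(\bu').
\]
Integrating gives $\abs{\mu_{\x,\y}}(I_\x)\le C\ell^{nd}\eps$. Exchanging $\x$ and $\y$ gives the same bound for $I_\y$. Since $Q_\Omega\le1$ on the exceptional event, $\E Q_\Omega(\x,\y;I)\le C\ell^{2nd}\eps$.
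\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Let $\cD=\{\Z^d\}$. We show by induction on $n$ that all the sets in the theorem equal $\Sigma^{(n)}_{\rm FM}$. Assume this for every $k<n$; for $n=1$ there is nothing to assume.

If $E\in\Sigma^{(n)}_{\rm MSA}$, then Definition~\ref{defMSA}(b) and the induction hypothesis show that the subsystems are localized at $E$. Propositions~\ref{P:msa} and~\ref{P:efc} then give
\[
\Sigma^{(n)}_{\rm MSA}\subset\Sigma^{(n)}_{\rm FM}\subset\Sigma^{(n)}_{\rm EXP}.
\]
For $g$ supported in $I$, we have $M^{(n,\sharp)}(p,g,t,\y)\le\norm g_\infty^2\sum_\bu\scal{d_S(\bu,\y)}^pQ(\bu,\y;I)$. Together with $d_H\le d_S$, this gives
\[
\Sigma^{(n)}_{\rm EXP}\subset\Sigma^{(n,\sharp)}_{\rm SI}\subset\Sigma^{(n,\sharp)}_{\rm TT}\subset\{\beta_{(n,\sharp)}<1/d\}\subset\{\beta_{(n,H)}<1/d\}.
\]
Finally, let $\beta_{(n,H)}(E)<1/d$. By Proposition~\ref{P:inherit} and the induction hypothesis,
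\[
E-\Sigma^{(n-k)}\subset\Sigma^{(k)}_{\rm MSA}=\Sigma^{(k)}_{\rm FM}\qquad(1\le k<n).
\]
This is condition (b) of Definition~\ref{defMSA}. It also allows us to apply Proposition~\ref{P:slow}, which gives condition (a). Hence $E\in\Sigma^{(n)}_{\rm MSA}$.
\end{proof}

\section{Complete localization in one dimension}\label{S:one}

Now let $d=1$, and let $\cD$ be the family of all intervals. The criterion in Proposition~\ref{P:crit} then contains no power of $L_0$, so it is enough to show that $\cT_L$ tends to zero, at any rate.

\begin{proposition}\label{P:escape}
Let $d=1$, and suppose the subsystems are localized at $E$. Then $\tau_L(a,\x)\to0$ in probability as $L\to\infty$, uniformly in $\Omega\in\cD$, $a\in\Omega$, $\x\in X_L(a)$ and $z\in D_{\delta_L}(E)$, where $\delta_L=L^{-2n-3}$.
\end{proposition}

\begin{proof}
By translation invariance we may take $a=0$. Let $\Phi(w)=(w-i)/(w+i)$. For $w,w'$ in the closed upper half-plane,
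\begin{equation}\label{cayley}
1-\abs{\Phi(w)}^2=\frac{4\Im w}{\abs{w+i}^2},\qquad\abs{\Phi(w)-\Phi(w')}\le2\min\{1,\abs{w-w'}\}.
\end{equation}
Put $\mathcal G=G^{0,L}(\x,\x)$ and $F=\Phi(\mathcal G)$. By \eqref{ward} and \eqref{cayley},
\[
\tau_L(0,\x)^2\le\tfrac12(1-\abs F)\abs{\mathcal G+i}^2.
\]
Lemma~\ref{L:weak} gives $\P\{\abs{\mathcal G}>t\}\le C/t$. It therefore suffices to prove that $\E\abs F\to1$ uniformly.

\emph{Step 1: two sites of small influence.} Let $\cF_j$ be the $\sigma$-algebra generated by the $\omega_b$ with $\abs b\le j$, and let $F_j=\E[F\mid\cF_j]$. Martingale increments are orthogonal, and $\abs F\le1$. So there is a nonrandom $j\in(L/2,L]$ with
\begin{equation}\label{incr}
\E\abs{F_j-F_{j-1}}^2\le2/L.
\end{equation}

\emph{Step 2: analytic continuation.} Fix the $\omega_b$ with $\abs b<j$. For $\Im\zeta_1,\Im\zeta_2\le0$, let $h(\zeta_1,\zeta_2)$ be the average of $F$ over the $\omega_b$ with $\abs b>j$, after $(\omega_{-j},\omega_j)$ has been replaced by $(\zeta_1,\zeta_2)$. Thus $F_j=h(\omega_{-j},\omega_j)$. If one of the sites $\pm j$ lies outside $\Omega$, then $h$ does not depend on the corresponding variable.

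For these $\zeta_1,\zeta_2$, the imaginary part of $H^{0,L}-z$ is at most $-\Im z$. Hence $h$ is holomorphic in a neighborhood of the product of the closed lower half-planes, and $\abs h\le1$ on that product. Let $f=(h-F_{j-1})/2$, so that $\abs f\le1$.

Let $\lambda\ge M$, and let $P(t)=\lambda/(\pi(t^2+\lambda^2))$ be the Poisson kernel at $-i\lambda$. Then $P\ge\gamma\rho$, where $\gamma=(2\pi\lambda\norm\rho_\infty)^{-1}\le1$. We use the subharmonicity of $\log\abs f$ in each variable, then $\log\abs f\le0$, and then Jensen's inequality:
\begin{align*}
\log\abs{f(-i\lambda,-i\lambda)}&\le\iint\log\abs{f(t_1,t_2)}\,P(t_1)P(t_2)\,dt_1dt_2\\
&\le\gamma^2\iint\log\abs{f(t_1,t_2)}\,\rho(t_1)\rho(t_2)\,dt_1dt_2\\
&\le\frac{\gamma^2}2\log\E\bigl[\abs{F_j-F_{j-1}}^2\mid\cF_{j-1}\bigr].
\end{align*}
Exponentiating and taking expectations, we get from \eqref{incr} and concavity that
\begin{equation}\label{cont}
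\E\abs{h(-i\lambda,-i\lambda)-F_{j-1}}\le2(2/L)^{\gamma^2/2}.
\end{equation}

\emph{Step 3: the walls.} Let $\Omega'=\Omega\cap[-j+1,j-1]\in\cD$. For large $L$ we have $\x\in(\Omega')^n$. Let $\widehat H$ be $H^{0,L}$ with $\omega_{\pm j}=-i\lambda$, and let $\widehat G=(\widehat H-z)^{-1}$. Extending $G_{\Omega'}\delta_\x$ by zero, we have
\[
(\widehat H-z)G_{\Omega'}\delta_\x=\delta_\x+\xi.
\]
Here $\xi$ is $\cF_{j-1}$-measurable, and is supported on configurations with a particle at $\pm j$. Thus $\widehat G\delta_\x=G_{\Omega'}\delta_\x-\widehat G\xi$. Since $\widehat G$ is symmetric and $\xi$ vanishes on $(\Omega')^n$,
\[
\widehat G(\x,\x)=G_{\Omega'}(\x,\x)+\xi^\top\widehat G\,\xi.
\]
As in \eqref{ward}, the compression of $\widehat G$ to configurations with a particle at $\pm j$ has norm at most $1/\lambda$. So the last term is bounded by $\norm\xi^2/\lambda$, whatever the values of the $\omega_b$ with $\abs b>j$.

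Now $\norm\xi\le C\sum_\bu\abs{G_{\Omega'}(\bu,\x)}$, where $\bu$ ranges over the configurations in $(\Omega')^n$ with a particle at $\pm(j-1)$. For these $\bu$ and large $L$,
\[
d_H(\bu,\x)\ge L/12\ge(\diam\bu)/24.
\]
Applying \eqref{split} in the domain $\Omega'$ gives $\E\norm\xi^{1/2}\le C\sum_\bu e^{-c\diam\bu}\le C$, uniformly in $L$. By \eqref{cayley},
\begin{equation}\label{wall}
\E\bigl|h(-i\lambda,-i\lambda)-\Phi(G_{\Omega'}(\x,\x))\bigr|\le2\,\E\min\{1,\norm\xi^2/\lambda\}\le C\lambda^{-1/4}.
\end{equation}

\emph{Step 4: conclusion.} The operator $H_{\Omega'}$ is self-adjoint, so $\Im G_{\Omega'}(\x,\x)\le\delta_L\norm{G_{\Omega'}(z)}^2$. By \eqref{wegner}, this is at most $1/L$, except with probability $C/L$. Hence $\E\abs{\Phi(G_{\Omega'}(\x,\x))}\ge1-C/L$. Combining this with \eqref{cont} and \eqref{wall},
\[
\E\abs F\ge\E\abs{F_{j-1}}\ge1-C/L-C\lambda^{-1/4}-2(2/L)^{\gamma^2/2}.
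\]
Let $L\to\infty$, and then $\lambda\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:one}]
We show by induction on $n$ that $\Sigma^{(n)}_{\rm FM}=\R$. Fix $E$. By the induction hypothesis, which is empty for $n=1$, the subsystems are localized at $E$. Let $L$ be large and $z\in D_{\delta_L}(E)$.

If $\x\in X_L(a)$ and $\y\in\B_{L+2}(a)\setminus\B_L(a)$, then $d_H(\x,\y)\ge2L/3$, and both diameters are at most $3L$. Moreover, $\y$ has a particle at one of four sites. Therefore \eqref{compare} and \eqref{split} give
\[
\E\tau_L(a,\x)^{1/2}\le C\sum_\y e^{-c(\diam\x+\diam\y)}\le Ce^{-c\diam\x}.
\]
By the Cauchy--Schwarz inequality, for every $\eps>0$,
\[
\E\tau_L(a,\x)^{1/4}\le\min\bigl\{Ce^{-c\diam\x},\ \eps^{1/4}+C\,\P\{\tau_L(a,\x)>\eps\}^{1/2}\bigr\}.
\]
The first bound is summable over the $\x$ with a particle at $a$. Proposition~\ref{P:escape} and dominated convergence now show that
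\[
\sup_{z\in D_{\delta_L}(E)}\cT_L(z)\to0\qquad\text{as }L\to\infty.
\]
By Proposition~\ref{P:crit}, $E\in\Sigma^{(n)}_{\rm FM}$. This completes the induction.

To finish, cover the compact set $S_n$ by finitely many of the intervals given by Proposition~\ref{P:efc}, and add the corresponding bounds.
\end{proof}

\appendix
\section{Wegner estimates}\label{A:W}

The following lemma needs monotonicity only along one direction in the space of potentials, while the averaging is done one variable at a time. This is why a bounded density suffices.

\begin{lemma}\label{L:W}
Let $K=K_0+\sum_{a\in\Gamma}\omega_aB_a$, where $\Gamma$ is finite and $K_0,B_a$ are Hermitian matrices. Suppose that $\sum_a\sigma_aB_a\ge1$ for some numbers $\sigma_a\in[-1,1]$. Then
\[
\E\tr\chi_{[-\eps,\eps]}(K)\le2\eps\norm\rho_\infty\sum_{a\in\Gamma}\rank B_a.
\]
\end{lemma}

\begin{proof}
The ordered eigenvalues $\lambda_j(\omega)$ of $K$ are Lipschitz functions, hence differentiable almost everywhere. By the min-max principle, $\lambda_j(\omega+t\sigma)\ge\lambda_j(\omega)+t$ for $t>0$. So $\sum_a\abs{\partial_a\lambda_j}\ge1$ almost everywhere, and
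\[
\tr\chi_{[-\eps,\eps]}(K)\le\sum_a\sum_j\abs{\partial_a\lambda_j}\,\chi_{[-\eps,\eps]}(\lambda_j).
\]
Fix $a$, freeze the other variables, and write $K=K(t)$ with $t=\omega_a$. By the change of variables formula for Lipschitz functions,
\[
\int_\R\sum_j\abs{\lambda_j'(t)}\,\chi_{[-\eps,\eps]}(\lambda_j(t))\,dt=\int_{-\eps}^\eps\ \sum_{t\in\R}\dim\ker(K(t)-\lambda)\,d\lambda.
\]
If $\lambda\notin\sigma(K(0))$ and $t\ne0$, then $\ker(K(t)-\lambda)$ is the eigenspace of $(K(0)-\lambda)^{-1}B_a$ for the eigenvalue $-1/t$. The dimensions of these eigenspaces add up to at most $\rank B_a$. Bounding $\rho$ by $\norm\rho_\infty$ and summing over $a$ proves the lemma.
\end{proof}

On $\ell^2(\Theta)$ we have $\sum_aN_a=n$ and $\sum_a\rank N_a\le n\abs\Theta$. So the choice $K=H_\Theta-\operatorname{Re}z$, $\sigma_a=1$, gives \eqref{wegner}.

\begin{proof}[Proof of Theorem~\ref{T:W}]
Each connected component of $\bigcup_i\Lambda_\ell(x_i)\cup\bigcup_i\Lambda_\ell(y_i)$ has diameter at most $2n(2\ell+1)\le6n\ell$. If every component contained as many particles of $\x$ as of $\y$, we could match them within components, and would get $d_S(\x,\y)\le6n\ell$. So some component $W$ contains $n_1$ particles of $\x$ and $n_2\ne n_1$ particles of $\y$. The function $\sum_{a\in W}N_a$ equals $n_1$ on $\Theta_1$ and $n_2$ on $\Theta_2$.

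Apply Lemma~\ref{L:W} to
\[
K=H_{\Theta_1}\otimes1-1\otimes H_{\Theta_2},\qquad B_a=N_a\otimes1-1\otimes N_a,
\]
with $\sigma_a=\chi_W(a)/(n_1-n_2)$. The eigenvalues of $K$ are the differences between eigenvalues of $H_{\Theta_1}$ and of $H_{\Theta_2}$. Since $\sum_a\sigma_aB_a=1$ and $\sum_a\rank B_a\le2n\abs{\Theta_1}\abs{\Theta_2}$, the theorem follows.
\end{proof}

\end{document}
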